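\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jz}{\langle\zeta\rangle}
\newcommand{\jo}{\langle\omega\rangle}

\begin{document}

\title{Exponential mixing of geodesic flows on non-compact manifolds of pinched negative curvature}
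\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If $N$ is a closed manifold of negative curvature, its geodesic flow is known to be exponentially mixing. We consider complete manifolds whose curvature is pinched negative with bounded derivatives, with no assumption on the ends or on the injectivity radius. We show that correlations for the Liouville measure decay exponentially if and only if the Laplacian has a spectral gap $\lambda>0$. The rate is at least $c\min(\lambda,1)$, where $c$ depends only on the dimension and the curvature bounds. In particular the geodesic flow is exponentially mixing whenever $N$ has finite volume. The proof uses the symplectic trapped set of the contact flow to build a quadratic form which the flow dissipates.
\end{abstract}

\section{Introduction}

In this paper we study the decay of correlations for contact Anosov flows on manifolds that need not be compact. The main example is the geodesic flow of a complete manifold $N$ of pinched negative curvature, with its Liouville measure.

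Exponential mixing of geodesic flows has been obtained in two ways. In constant curvature, Moore \cite{Mo} and Ratner \cite{Ra} derived it from representation theory. This method allows cusps, and it gives the rate in terms of the spectral gap of the Laplacian. In variable curvature it is due to Dolgopyat \cite{Do} for closed surfaces and to Liverani \cite{Li} for contact Anosov flows on closed manifolds. The size of the gap at high frequency was then found by Tsujii \cite{Ts} and by Nonnenmacher and Zworski \cite{NZ}. These works treat low frequencies by compactness, so they do not relate the rate to the Laplacian and do not cover cusps.

For non-compact manifolds of finite volume and variable curvature, Guedes Bonthonneau and Weich \cite{GW} continued the resolvent of the flow meromorphically, assuming that the cusps are exactly hyperbolic. Exponential mixing needs in addition a resolvent bound in a full strip. To our knowledge exponential mixing has remained open for these manifolds, even under that assumption on the cusps.

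We prove it here for arbitrary cusps, in every dimension, when the derivatives of the curvature are bounded. The main results are Theorems \ref{thm:region} and \ref{thm:mixing}. The first gives a region without resonances whose shape depends only on local geometric bounds and on the spectral gap $\lambda$ of the Laplacian. The second shows that correlations decay like $e^{-c\lambda t}$, and that a spectral gap is necessary. The linear dependence on $\lambda$ is optimal, by Proposition \ref{prop:hyp}. Corollary \ref{cor:finite} is the case of finite volume. Corollary \ref{cor:covers} characterizes the families of coverings of a closed manifold that mix at a uniform rate.

The method starts from the geometric picture of Faure and Tsujii \cite{FT1,FT2}. The lift of a contact Anosov flow to $T^*M$ has a trapped set $K=\R\alpha$ which is symplectic away from the zero section and normally hyperbolic. At frequency $\omega$ they place an escape function at distance $|\omega|^{1/2}$ from $K$, and the quantization of the transverse directions produces the band structure. We keep this scale. We then write the quantized escape function in divergence form, in terms of the derivative $d-i\omega\alpha$ which measures the displacement from $K$. All errors are then controlled by this derivative, and no compact remainder appears. The only global information required is a Poincar\'e inequality.

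Several tools come from earlier work. Escape functions for Anosov systems are due to Faure, Roy and Sj\"ostrand \cite{FRS,FS}. A second small parameter near the trapped set is used in \cite{DDZ,NZ}, and a related magnetic calculus in \cite{Ch}. Quadratic Lyapunov forms go back to Lewowicz \cite{Le}. Correcting the $L^2$ norm by a mixed derivative term is the method of hypocoercivity \cite{Vi}.

In related directions, Li and Pan \cite{LP} proved exponential mixing of the Bowen--Margulis--Sullivan measure for geometrically finite hyperbolic manifolds with cusps. Burns, Masur, Matheus and Wilkinson \cite{BMMW} treated a class of incomplete surfaces. Oh and Winter \cite{OW} obtained uniform rates for congruence coverings in constant curvature. Recently Moy \cite{Moy} obtained a spectral gap for Ruelle resonances on random coverings of a closed Anosov surface.

\section{Contact Anosov flow with locally bounded geometry}

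Let $\alpha$ be a contact form on a connected manifold $M$ of dimension $2d+1\geq3$, with Reeb field $X$ and flow $\phi_t$. For $\zeta\in T_x^*M$ we write $\zeta_0=\zeta(X)$, and $\zeta_H$ for the restriction of $\zeta$ to $\ker\alpha$. The lifted flow and its generator are
\[
\kappa_t\zeta=\zeta\circ D\phi_t\in T^*_{\phi_{-t}x}M,\qquad \cX a=\tfrac{d}{dt}\,a\circ\kappa_t\big|_{t=0}.
\]
The function $\zeta_0$ is invariant under $\kappa_t$.

\begin{defn}\label{def:flow}
The flow is a \textbf{contact Anosov flow with locally bounded geometry} if $M$ carries a complete metric with the following properties.
\begin{enumerate}
\item The curvature tensor, the form $\alpha$ and all their covariant derivatives are bounded. Some normal covering $\widetilde M$ of $M=\Gamma\backslash\widetilde M$ has positive injectivity radius.
\item $X$ is a unit vector orthogonal to $\ker\alpha$, and $\alpha\wedge(d\alpha)^d$ is a constant multiple of the Riemannian volume $dx$.
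\item There is a real quadratic form $Q$ in $\zeta_H$, bounded with all its covariant derivatives, such that
\begin{equation}\label{eq:lyap}
\cX Q\leq-|\zeta_H|^2 .
\end{equation}
\end{enumerate}
\end{defn}

Throughout, $c$ and $C$ denote positive constants that depend only on $d$ and on the bounds in this definition. They do not depend on $\Gamma$. The injectivity radius of $M$ itself may be zero.

\begin{rem}
A contact Anosov flow on a closed manifold satisfies the definition, with a metric adapted to $\alpha$. Take $Q(\zeta)=\int_0^T(|(\kappa_{-t}\zeta)_H|^2-|(\kappa_t\zeta)_H|^2)\,dt$. Then $\cX Q=2|\zeta_H|^2-|(\kappa_T\zeta)_H|^2-|(\kappa_{-T}\zeta)_H|^2$, which gives (\ref{eq:lyap}) for $T$ large.
\end{rem}

\begin{defn}
Let $\Pi$ be the orthogonal projector of $L^2(M)$ on the constants if $M$ has finite volume, and $\Pi=0$ otherwise. The \textbf{spectral gap} of $M$, truncated at $1$, is the largest $\lambda=\lambda(M)\in[0,1]$ such that
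\begin{equation}\label{eq:poincare}
\lambda\|u-\Pi u\|^2\leq\|du\|^2\qquad\text{for all }u\in H^1(M).
\end{equation}
\end{defn}

Here and below, a norm without index is the $L^2$ norm.

\begin{defn}
A complete connected manifold $N$ of dimension $d+1\geq2$ has \textbf{pinched negative curvature with bounded derivatives} if its sectional curvatures are at most $-a^2$ for some $a>0$, and $\sup_N|\nabla^kR|<\infty$ for every $k\geq0$.
\end{defn}

\begin{lem}\label{lem:geod}
For such $N$, the geodesic flow on the unit tangent bundle $M=SN$ satisfies Definition \ref{def:flow}, with bounds depending only on $d$, $a$ and the numbers $\sup|\nabla^kR|$. Moreover $\lambda(SN)=\lambda(N)$.
\end{lem}

\begin{proof}
Use the Sasaki metric and $\widetilde M=S\widetilde N$, where $\widetilde N$ is the universal covering. Since $\widetilde N$ has bounded geometry and infinite injectivity radius, properties 1 and 2 hold.

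The form $d\alpha$ identifies $\zeta_H$ isometrically with the initial data $(J,J')$ of a normal Jacobi field. Under this identification $\kappa_t$ becomes $D\phi_{-t}$. The Jacobi equation gives $\langle J,J'\rangle'\geq|J'|^2+a^2|J|^2$. Hence $Q=\langle J,J'\rangle/\min(1,a^2)$ satisfies (\ref{eq:lyap}).

Write $u=u_0+u_1$, where $u_0$ is the average of $u$ on the fibres. The first nonzero eigenvalue of $S^d$ is $d\geq1$, so $\|u_1\|$ is bounded by the norm of the vertical gradient of $u$. Parallel transport preserves the measure of the fibres, so $\|du_0\|$ is bounded by the norm of the horizontal gradient. This gives $\lambda(SN)\geq\lambda(N)$. Functions lifted from $N$ give the other inequality.
\end{proof}

\section{The transfer operator}

\begin{defn}
The \textbf{transfer operator} is the unitary group $\cL_tu=u\circ\phi_t$ on $L^2(M)$. The \textbf{correlation function} of $u,v\in L^2(M)$ and its Laplace transform are
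\[
C_{u,v}(t)=\langle\cL_t(u-\Pi u),v\rangle,\qquad
\widehat C_{u,v}(s)=\int_0^\infty e^{-st}C_{u,v}(t)\,dt\quad(\re s>0).
\]
\end{defn}

\begin{rem}
Let $H^\infty(M)$ be the space of functions all of whose covariant derivatives are in $L^2$. The derivatives of $\phi_t$ are bounded, locally uniformly in $t$. So $\cL_t$ preserves $H^\infty(M)$, and $t\mapsto\cL_tu$ is smooth in every Sobolev norm for $u$ in this space.
\end{rem}

The following result is quoted for comparison and will not be used.

\begin{thm}[\cite{Do,Li}]
\textbf{``compact case''.} For a smooth contact Anosov flow on a closed connected manifold, the correlations of H\"older functions decay exponentially.
\end{thm}

In that case $\widehat C_{u,v}$ is meromorphic for smooth $u,v$, and its poles are the Ruelle--Pollicott resonances \cite{FS}. In our setting the spectrum need not be discrete. We only look for a region in which $\widehat C_{u,v}$ is holomorphic.

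\section{Example of a hyperbolic surface of finite area}

In constant curvature the slowest decay can be read from the spherical functions.

\begin{prop}[see \cite{Ra}]\label{prop:hyp}
Let $N$ be a hyperbolic surface of finite area with $\lambda=\lambda(N)<1/4$, and let $u$ be the lift to $SN$ of an eigenfunction with eigenvalue $\lambda$. Then, as $t\to+\infty$,
\[
C_{u,u}(t)\asymp e^{-\gamma t},\qquad \gamma=\tfrac12-\sqrt{\tfrac14-\lambda}\in[\lambda,2\lambda].
\]
\end{prop}

Cyclic coverings of a closed surface have arbitrarily small $\lambda$. So no general bound for the rate can be better than a constant times $\lambda$.

\section{Exponential mixing for general contact Anosov flows}

We now ask whether the spectral gap still governs the decay when there is no group structure. For $\omega\in\R$ we write
\[
\jo=(1+\omega^2)^{1/2},\qquad \nu=|\omega|/\jo .
\]

\begin{thm}\label{thm:region}
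\textbf{``resonance-free region''.} Consider a contact Anosov flow with locally bounded geometry and spectral gap $\lambda\geq0$. For $u,v\in H^1(M)$, the function $\widehat C_{u,v}$ extends holomorphically to the set of $s=\sigma+i\omega$ with $\sigma>-c(\lambda+\nu^2)$. On this set,
\begin{equation}\label{eq:region}
|\widehat C_{u,v}(s)|\leq\frac{C\jo}{\lambda+\nu^2}\,\|u\|_{H^1}\|v\|_{H^1}.
\end{equation}
\end{thm}

\begin{thm}\label{thm:mixing}
\textbf{``exponential mixing''.} If in addition $\lambda>0$, then for all $u,v\in H^1(M)$ and $t\geq0$,
\begin{equation}\label{eq:mixing}
|C_{u,v}(t)|\leq C\lambda^{-1/2}e^{-c\lambda t}\,\|u\|_{H^1}\|v\|_{H^1}.
\end{equation}
Conversely, if for one time $t>0$ we have $|C_{u,v}(t)|\leq\frac14\|u\|_{H^1}\|v\|_{H^1}$ for all $u,v$, then $\lambda\geq\min(1,(2t)^{-2})$.
\end{thm}

\begin{rem}
Theorem \ref{thm:region} needs no spectral gap away from $\omega=0$. By Stone's formula, the generator therefore always has absolutely continuous spectrum away from $0$. We do not compute $c$; on a closed manifold the gap at high frequency given by \cite{Ts,NZ} is more precise. The results concern the contact volume. They say nothing about other Gibbs measures.
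\end{rem}

\subsection*{Consequences for geodesic flows}

\begin{cor}\label{cor:finite}
Let $N$ have finite volume and pinched negative curvature with bounded derivatives. Let $m$ be the Liouville probability measure on $SN$. For every $\beta\in(0,1]$ there are $A,\gamma>0$ such that, for all bounded $\beta$-H\"older functions $u,v$ on $SN$ and $t\geq0$,
\[
\Big|\int(u\circ\phi_t)\,v\,dm-\int u\,dm\int v\,dm\Big|\leq Ae^{-\gamma t}\|u\|_{C^\beta}\|v\|_{C^\beta}.
\]
\end{cor}

\begin{cor}\label{cor:covers}
Let $N_0$ be a closed manifold of negative curvature.
\begin{enumerate}
\item Consider a family of finite connected coverings of $N_0$. Their geodesic flows satisfy $|C_{u,v}(t)|\leq Ae^{-\gamma t}\|u\|_{H^1}\|v\|_{H^1}$, with $A,\gamma>0$ independent of the covering, if and only if the Schreier graphs of the coverings form a family of expanders.
\item An infinite connected normal covering of $N_0$ satisfies such a bound if and only if its deck group is not amenable.
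\end{enumerate}
\end{cor}

\subsection*{Outline of the proof}

\paragraph{The trapped set.}
At frequency $\omega$ the trapped set is the graph of $\omega\alpha$. We describe a covector $\xi$ by $\zeta=h(\xi-\omega\alpha)$, where $h=\eps\jo^{-1/2}$ and $\eps$ is a small constant. Since $\alpha$ is invariant, $\zeta$ evolves by $\kappa_t$. It is the symbol of the operator $D=-ih(d-i\omega\alpha)$. Section \ref{sec:calc} sets up the corresponding calculus on $\widetilde M$ and transfers its estimates to $M$.

\paragraph{The uncertainty principle.}
Because $K$ is symplectic, the components of $D$ do not commute. So $Du$ cannot be small compared with $u$ unless $\omega$ is small, and for small $\omega$ the Poincar\'e inequality takes over. Section \ref{sec:unc} proves these two facts in norms of negative order.

\paragraph{The energy.}
In Section \ref{sec:energy} we construct an escape function $e(\zeta)=1+b(\zeta;\zeta)$, where $b(\zeta;\cdot)$ is a quadratic form. We quantize it as $\|u\|^2+\re\langle\Op(b)Du,Du\rangle$. The first term is conserved. The derivative of the second is negative, with errors that are quadratic in $Du$ and carry a factor $\eps$. Section \ref{sec:proofs} deduces the theorems.

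\section{Semiclassical calculus near the trapped set}\label{sec:calc}

Let $\omega\in\R$ and $0<\eps\leq1$. Put $n=2d+1$ and
\[
r=\jo^{-1/2},\qquad h=\eps r,\qquad \nabla^\omega=d-i\omega\alpha,\qquad D=-ih\nabla^\omega .
\]
Until Section \ref{sec:proofs}, \emph{all constants are independent of $\omega$ and $\eps$}, and $\eps$ is assumed smaller than such a constant. We have $h^2|\omega|=\eps^2\nu$. We write $D\wedge$ for the extension of $D$ to one-forms. Then
\begin{equation}\label{eq:curl}
D\cL_tu=\phi_t^*Du,\qquad D\wedge Du=ih^2\omega\,u\,d\alpha .
\end{equation}

\paragraph{Charts.}
Fix $r_0>0$ much smaller than the injectivity radius of $\widetilde M$. At $x\in\widetilde M$ we use the chart $y\mapsto\exp_x(ry)$, $|y|<10r_0$. We trivialize tensor bundles by radial parallel transport, and we multiply sections by $e^{-i\omega r\alpha_x(y)}$. Then $\nabla^\omega$ becomes $d-iA_x$, where
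\[
A_x=\omega\big(\text{pull-back of }\alpha-r\alpha_x\big).
\]
The form in parentheses is $O(r^2)$ with all its $y$-derivatives, so $A_x$ is bounded in $C^\infty$. The changes of coordinates between overlapping charts are bounded in $C^\infty$. So are the changes of gauge, since the differential of their phase is the difference of two forms $A_x$. Thus we have a uniform atlas in the sense of \cite{Sh}. In it, $D$ is a semiclassical differential operator with parameter $\eps$ and uniformly bounded coefficients.

\paragraph{Operators.}
Let $S^\mu$ be the class of symbols $a(x,\zeta)$ on $T^*M$, possibly with values in homomorphisms of tensor bundles, such that $|\nabla_x^j\partial_\zeta^ka|\leq C_{jk}\jz^{\mu-k}$.

Let $\Psi^\mu$ be the class of $\Gamma$-invariant operators on $\widetilde M$ with the following properties. Their kernels are supported at distance $O(r)$ from the diagonal, and are $O(\eps^\infty)$ in $C^\infty$ away from it, in the charts above. In these charts they are semiclassical pseudodifferential operators with parameter $\eps$ and symbols of order $\mu$ and type $(1,0)$, with bounds uniform in $x,\omega,\eps$. Such operators act on $\Gamma$-invariant sections, that is, on $M$.

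For $a\in S^\mu$ we set
\begin{equation}\label{eq:Op}
\Op(a)u(x)=\frac1{(2\pi h)^n}\iint e^{-i\zeta(w)/h}a(x,\zeta)\,\chi(|w|/r)\,\tau_{x,w}\,u(\exp_xw)\,dw\,d\zeta .
\end{equation}
Here $\chi\geq0$ is a smooth cutoff supported in $[0,r_0)$ and equal to $1$ on $[0,r_0/2]$. The map $\tau_{x,w}$ is parallel transport back to $x$ along the geodesic, multiplied by $\exp(-i\omega\int\alpha)$, the integral being taken along the same geodesic.

The usual symbolic calculus \cite[Ch.~9 and 14]{Zw}, applied in the charts, gives $\Op(a)\in\Psi^\mu$ and
\begin{equation}\label{eq:comp}
\Op(a)\Op(a')-\Op(aa')\in\eps\Psi^{\mu+\mu'-1},\qquad \Op(a)^*-\Op(a^*)\in\eps\Psi^{\mu-1}.
\end{equation}
Modulo $\eps\Psi^0$, the operators $D$ and $D\wedge$ are the quantizations of $\zeta$ and $\zeta\wedge$.

\paragraph{Partition of unity.}
For $x\in\widetilde M$ let $\chi_x(x')=k(x')\chi(\mathrm{dist}(x,x')/r)$, where $k>0$ is chosen so that $\int_{\widetilde M}\chi_x(x')^2dx=1$ for every $x'$. The functions $r^{n/2}\chi_x$ are bounded in $C^\infty$ in the charts. If $\tilde u,\tilde v$ are the lifts of $u,v$ to $\widetilde M$, unfolding an integral over $\Gamma\backslash(\widetilde M\times\widetilde M)$ gives
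\begin{equation}\label{eq:unfold}
\langle u,v\rangle_{L^2(M)}=\int_M\langle\chi_x\tilde u,\chi_x\tilde v\rangle_{L^2(\widetilde M)}\,dx .
\end{equation}
We define
\[
\|u\|_p^2=\int_M\|\chi_x\tilde u\|_{p,x}^2\,dx,\qquad \|f\|_{p,x}=r^{n/2}\|\langle\eps\partial_y\rangle^pf\|_{L^2(\R^n)},
\]
where $f$ is read in the chart at $x$. By (\ref{eq:unfold}), the norm $\|\cdot\|_0$ is uniformly equivalent to the $L^2$ norm, and
\begin{equation}\label{eq:dual}
|\langle u,v\rangle|\leq C\|u\|_p\|v\|_{-p},\qquad \|u\|_1\leq C(\|u\|+\|Du\|).
\end{equation}

The next lemma is the reason why the injectivity radius of $M$ plays no role.

\begin{lem}\label{lem:garding}
If $A\in\Psi^\mu$, then $\|Au\|_{p-\mu}\leq C\|u\|_p$. If $a\in S^\mu$ is Hermitian and $a\geq c_0\jz^{\mu-1}$ with $c_0\geq0$, then
\begin{equation}\label{eq:garding}
\re\langle\Op(a)u,u\rangle\geq(c\,c_0-C\eps)\|u\|^2_{(\mu-1)/2}.
\end{equation}
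Here $C$ also depends on the symbol bounds, on $p$ and on $c_0$.
\end{lem}

\begin{proof}
Write $\chi_xA\tilde u=\int(\chi_xA\chi_{x'})\chi_{x'}\tilde u\,dx'$. The operator $\chi_xA\chi_{x'}$ has norm $O(r^{-n})$ from $\|\cdot\|_{p,x'}$ to $\|\cdot\|_{p-\mu,x}$, and it vanishes unless $\mathrm{dist}(x,x')\leq Cr$. Balls of radius $Cr$ in $\widetilde M$ have volume $O(r^n)$. The Cauchy--Schwarz inequality and unfolding give the first claim.

For the second, let $A=\Op(a)$. By (\ref{eq:unfold}),
\[
\langle Au,u\rangle=\int_M\Big(\langle A\chi_x\tilde u,\chi_x\tilde u\rangle+\langle[\chi_x,A]\tilde u,\chi_x\tilde u\rangle\Big)dx .
\]
The commutator gains one order and a factor $\eps$. By the argument just given, it contributes $O(\eps)\|u\|^2_{(\mu-1)/2}$.

The first term is computed in a single chart. There we apply the sharp G{\aa}rding inequality for systems \cite[Thm.~18.6.14]{Ho}: a nonnegative Hermitian symbol of order $\mu$ on $\R^n$ has a quantization bounded below by $-C\eps\|\cdot\|^2_{(\mu-1)/2}$. Applied to $a-c\,c_0\langle\xi\rangle^{\mu-1}$, where $\xi$ is the Fourier variable of the chart and $c$ is small, it gives (\ref{eq:garding}) after integration in $x$.
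\end{proof}

In the charts the vector field $X$ has size $1/r$, so its commutators need a separate argument. We view a symmetric endomorphism $b(x,\zeta)$ of $T_x^*M$ as a quadratic form $b(\zeta;\eta)$ in $\eta$, and we put $(\cX b)(\zeta;\eta)=\frac d{dt}b(\kappa_t\zeta;\kappa_t\eta)|_{t=0}$.

\begin{lem}\label{lem:egorov}
For such a symbol $b\in S^\mu$ there is $R\in\Psi^{\mu-1}$ such that, for one-forms $\eta$ with all derivatives in $L^2$,
\[
\tfrac d{dt}\big\langle\Op(b)\phi_t^*\eta,\phi_t^*\eta\big\rangle\big|_{t=0}=\big\langle(\Op(\cX b)+\eps R)\eta,\eta\big\rangle .
\]
\end{lem}

\begin{proof}
The flow preserves the volume. We may therefore move the derivative onto the kernel of $\Op(b)$, where it acts along the vector field $-(X,X)$ on pairs $(x,x')$. Write $x'=\exp_xw$. Along $(X,X)$ we have:
\begin{itemize}
\item the covariant derivative of $w$ is $\nabla_wX+O(|w|^2)$;
\item the Jacobian of $\exp_x$ and the Levi-Civita transport have derivatives $O(|w|)$, and the transport of $\nabla X$ from $x'$ to $x$ differs from $\nabla X(x)$ by $O(|w|)$;
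\item the derivative of $\int_x^{x'}\alpha$ is $O(|w|^3)$.
\end{itemize}
Each remainder is smooth with bounded derivatives.

To check the third point, let $\gamma:[0,1]\to\widetilde M$ be the geodesic from $x$ to $x'$, and let $Y$ be the Jacobi field equal to $X$ at both ends. Since $\alpha(X)=1$, the derivative is $\int_0^1d\alpha(Y,\dot\gamma)$. Now $Y-X=O(|w|^2)$, $\dot\gamma=O(|w|)$ and $d\alpha(X,\cdot)=0$.

The terms without remainder describe the linearized flow, which has determinant one. After Fourier transform in $w$ they give $\Op(\cX b)$. Derivatives of the cutoff $\chi$ are supported away from $w=0$ and give $O(\eps^\infty)$ smoothing operators.

In the variable $y=w/r$, the remainders act on the kernel as $r\,O(|y|^2)\partial_y$, $r\,O(|y|)$ and $\omega r^3O(|y|^3)$. We have $r\leq1$ and $|\omega|r^3\leq1$. Each factor $y$ lowers the order by one and gains $\eps$, while $\partial_y$ raises the order by one and loses $\eps$. So all remainders belong to $\eps\Psi^{\mu-1}$.
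\end{proof}

\section{The uncertainty principle}\label{sec:unc}

The following lemma is the only place where the contact condition and the spectral gap enter the estimates.

\begin{lem}\label{lem:unc}
For $u\in H^\infty(M)$ we have $\eps\nu\|u\|\leq C\|Du\|$. If $|\omega|\leq1$, we also have $\eps\sqrt\lambda\,\|u-\Pi u\|\leq C\|Du\|$.
\end{lem}

\begin{proof}
The one-form $\theta=\bar u\,\nabla^\omega u$ satisfies
\[
d\theta=\overline{\nabla^\omega u}\wedge\nabla^\omega u-i\omega|u|^2d\alpha .
\]
Since $M$ is complete and all the terms are integrable, Stokes' formula gives $\int d\theta\wedge\alpha\wedge(d\alpha)^{d-1}=\int\theta\wedge(d\alpha)^d$. As $\alpha\wedge(d\alpha)^d$ is a nonzero multiple of $dx$, we obtain
\[
|\omega|\|u\|^2\leq C\|\nabla^\omega u\|^2+C\|u\|\|\nabla^\omega u\| .
\]
Hence $\|\nabla^\omega u\|^2\geq c\min(|\omega|,\omega^2)\|u\|^2\geq c\nu^2\jo\|u\|^2$. Multiplying by $h^2$ gives the first claim.

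If $|\omega|\leq1$, it follows that $\|du\|\leq\|\nabla^\omega u\|+|\omega|\|u\|\leq C\|\nabla^\omega u\|$. Also $h\geq\eps/2$. The second claim then follows from (\ref{eq:poincare}).
\end{proof}

\begin{lem}\label{lem:weak}
For $u\in H^\infty(M)$ with $\Pi u=0$,
\begin{equation}\label{eq:weak}
\eps^2(\lambda+\nu^2)\|u\|^2_{-1/4}\leq C\|Du\|^2_{-5/4}.
\end{equation}
\end{lem}

\begin{proof}
Let $\rho\geq0$ be a smooth radial function of integral one, supported in $|w|<r_0/2$. Set
\begin{equation}\label{eq:J}
Ju(x)=\int_{T_xM}\rho(w)\,\tau_{x,hw}\,u(\exp_xhw)\,dw .
\end{equation}
We claim that
\begin{equation}\label{eq:Jid}
Ju-u=B_1Du,\qquad DJu=B_2Du+\eps^2\nu B_3u,
\end{equation}
with $B_1\in\Psi^{-1}$ and $B_2,B_3\in\Psi^{-\infty}$.

The fundamental theorem of calculus along the geodesics gives the first identity. It gives $B_1=\Op(b_1)$, where
\[
b_1(\zeta)=i\int_0^1\!\!\int\rho(w)\,w\,e^{it\zeta(w)}dw\,dt\ \in S^{-1}.
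\]
For the second identity, differentiate (\ref{eq:J}) in a direction $Z$, keeping $w$ parallel. The measure $\rho(w)dw$ is then constant. Let $Y$ be the Jacobi field along $\gamma(t)=\exp_x(thw)$ with $Y(0)=Z$ and $Y'(0)=0$. The derivative $\nabla^\omega_Z$ of $\tau_{x,hw}u(\exp_xhw)$ is
\[
\tau_{x,hw}\Big(\nabla^\omega_{Y(1)}u-i\omega\,u\int_0^1d\alpha(Y,\dot\gamma)\,dt\Big).
\]
The integral is $h$ times a smooth bounded function, and $h^2|\omega|=\eps^2\nu$. The resulting operators have smooth kernels at scale $h$, like $J$. This proves (\ref{eq:Jid}).

Write $G=\|Du\|_{-5/4}$. By (\ref{eq:Jid}) and Lemma \ref{lem:garding},
\begin{equation}\label{eq:Jest}
\|u-Ju\|_{-1/4}\leq CG,\qquad \|DJu\|\leq CG+C\eps^2\nu\|u\|_{-1/4}.
\end{equation}
Lemma \ref{lem:unc} applied to $Ju$ gives
\[
\eps\nu\|u\|_{-1/4}\leq CG+C\eps^2\nu\|u\|_{-1/4}.
\]
For small $\eps$ this yields $\eps\nu\|u\|_{-1/4}\leq CG$, and then $\|DJu\|\leq CG$. If $|\omega|\geq1$, then $\lambda\leq2\nu^2$ and we are done.

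If $|\omega|\leq1$, Lemma \ref{lem:unc} gives $\eps\sqrt\lambda\|Ju-\Pi Ju\|\leq CG$. When the volume is finite we have $\|1\|_{1/4}\leq C\|1\|$ by (\ref{eq:dual}). Since $\Pi u=0$,
\[
\|\Pi Ju\|=|\langle Ju-u,1\rangle|/\|1\|\leq CG .
\]
Together with (\ref{eq:Jest}), this gives $\eps\sqrt\lambda\|u\|_{-1/4}\leq CG$.
\end{proof}

\section{The escape function and the energy}\label{sec:energy}

\begin{lem}\label{lem:escape}
There is a real symbol $e\in S^{1/2}$, equal to $1+Q(\zeta)\jz^{-2}$ in a uniform neighbourhood of $\zeta=0$, such that
\begin{equation}\label{eq:escape}
e\geq c\jz^{-1/2},\qquad \cX e\leq-c\,e\,\frac{|\zeta_H|^2}{\jz^2}.
\end{equation}
\end{lem}

\begin{proof}
Let $q=Q\jz^{-2}$. Since $\zeta_0$ is invariant, $|\cX\jz^2|\leq C|\zeta_H|^2$. By (\ref{eq:lyap}) there is $\delta\in(0,1/4]$ such that
\begin{equation}\label{eq:q}
\cX q\leq-\tfrac12|\zeta_H|^2\jz^{-2}\qquad\text{where }|q|\leq2\delta .
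\end{equation}
Let $\psi_+$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\delta]$ and to $1$ on $[2\delta,\infty)$. Put $\psi_-(t)=\psi_+(-t)$ and $\psi_0=1-\psi_+-\psi_-$. Define
\[
e=\sum_{j\in\{-,0,+\}}\psi_j(q)\,e_j,\qquad e_-=\tfrac12(1-Q)^{-1/4},\quad e_0=1+q,\quad e_+=2(1+Q)^{1/4}.
\]
On the support of $\psi_\pm(q)$ we have $\pm Q\geq\delta\jz^2$. Hence $e\in S^{1/2}$ and $e\geq c\jz^{-1/2}$.

On the support of $\psi_j(q)$, the function $e_j$ satisfies the second inequality of (\ref{eq:escape}). This follows from (\ref{eq:q}) for $j=0$, and from $\cX e_\pm=\frac14e_\pm\,\cX Q/(1+|Q|)$ for $j=\pm$. The derivatives of the cutoffs contribute
\[
\big(\psi_+'(q)(e_+-e_0)+\psi_-'(q)(e_--e_0)\big)\cX q .
\]
This is nonpositive by (\ref{eq:q}), because $e_-\leq\frac12\leq e_0\leq\frac32\leq e_+$ on the relevant supports.
\end{proof}

We now put $e$ in divergence form. Define
\[
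b(\zeta;\eta)=\frac{Q(\eta)}{\jz^2}+\frac{e(\zeta)-1-q(\zeta)}{|\zeta|^2}\,|\eta|^2,\qquad p=e\jz^{-2}.
\]
The second term of $b$ vanishes near $\zeta=0$. Thus $b,p\in S^{-3/2}$, and
\begin{equation}\label{eq:b}
1+b(\zeta;\zeta)=e(\zeta),\qquad (\cX b)(\zeta;\zeta)=\cX e(\zeta),\qquad (\cX b)(0;\eta)=\cX Q(\eta).
\end{equation}

\begin{defn}
Let $D_Xu=(Du)(X)=-ih(X-i\omega)u$. The \textbf{energy}, the \textbf{dissipation} and the \textbf{neutral term} of $u\in H^\infty(M)$ are
\begin{align*}
\cE(u)&=\|u\|^2+\re\langle\Op(b)Du,Du\rangle,\\
\cD(u)&=\re\langle\Op(p)Du,Du\rangle,\\
\cN(u)&=\re\langle\Op(p)D_Xu,D_Xu\rangle .
\end{align*}
We write $\cE(u,v)$ for the Hermitian form associated with $\cE$.
\end{defn}

\begin{lem}\label{lem:compare}
For $u\in H^\infty(M)$ with $\Pi u=0$,
\begin{gather}
c\|u\|^2_{-1/4}\leq\cE(u)\leq C\|u\|^2_{1/4},\label{eq:E}\\
\cD(u)\geq c\|Du\|^2_{-5/4},\qquad \cD(u)\geq c\,\eps^2(\lambda+\nu^2)\,\cE(u),\label{eq:D}\\
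\cN(u)\leq2\cE(u),\qquad \cN(u)\leq C\eps^2\cE((X-i\omega)u).\label{eq:N}
\end{gather}
\end{lem}

\begin{proof}
By (\ref{eq:comp}) and (\ref{eq:b}), up to errors $O(\eps)\|u\|^2_{-1/4}$, the forms $\cE$, $\cD$, $\cN$ are equal to $\re\langle\Op(a)u,u\rangle$ with $a=e$, $p|\zeta|^2$, $p\zeta_0^2$ respectively.

Lemma \ref{lem:garding} and (\ref{eq:escape}) give (\ref{eq:E}). The same lemma, applied on one-forms to $p\geq c\jz^{-5/2}$, gives the first inequality of (\ref{eq:D}). Since $e-p|\zeta|^2=p\in S^{-3/2}$, we have $\cE(u)\leq\cD(u)+C\|u\|^2_{-1/4}$. The second inequality of (\ref{eq:D}) then follows from Lemma \ref{lem:weak}.

Since $e-p\zeta_0^2\geq0$, inequality (\ref{eq:garding}) gives $\cN(u)\leq\cE(u)+C\eps\|u\|^2_{-1/4}\leq2\cE(u)$. Finally,
\[
\cN(u)\leq C\|D_Xu\|^2_{-3/4}\leq Ch^2\|(X-i\omega)u\|^2_{-1/4},
\]
and we conclude by (\ref{eq:E}).
\end{proof}

\begin{prop}\label{prop:diss}
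\textbf{``dissipation of the energy''.} For $u\in H^\infty(M)$ with $\Pi u=0$,
\begin{equation}\label{eq:diss}
2\re\cE(Xu,u)\leq-c\,\cD(u)+\cN(u).
\end{equation}
\end{prop}

\begin{proof}
Put $\eta=Du$ and $G=\|\eta\|_{-5/4}$. The $L^2$ norm is conserved by the flow. By (\ref{eq:curl}) and Lemma \ref{lem:egorov},
\begin{equation}\label{eq:step1}
2\re\cE(Xu,u)=\tfrac d{dt}\cE(\cL_tu)\big|_{t=0}=\re\langle\Op(\cX b)\eta,\eta\rangle+O(\eps)G^2 .
\end{equation}
For a small constant $c_1\in(0,\frac12]$, consider the symbol $\beta\in S^{-3/2}$ given by
\[
\beta(\zeta;\xi)=-(\cX b)(\zeta;\xi)+p(\zeta)\big(|\xi_0|^2-c_1|\xi|^2\big),\qquad \xi\in T_x^*M .
\]
By (\ref{eq:comp}) and (\ref{eq:step1}),
\begin{equation}\label{eq:step2}
2\re\cE(Xu,u)=\cN(u)-c_1\cD(u)-\re\langle\Op(\beta)\eta,\eta\rangle+O(\eps)G^2 .
\end{equation}
In view of (\ref{eq:D}), it suffices to prove that $\re\langle\Op(\beta)\eta,\eta\rangle\geq-C\eps G^2$.

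The symbol $\beta$ has two positivity properties. First, (\ref{eq:b}) and (\ref{eq:escape}) give $\beta(\zeta;\zeta)\geq0$ for all $\zeta$, once $c_1$ is small. Second, (\ref{eq:b}) and (\ref{eq:lyap}) give $\beta(0;\xi)\geq\frac12|\xi|^2$. Hence $\beta(\zeta;\cdot)$ is a nonnegative form for $|\zeta|\leq\delta_1$, with a uniform $\delta_1>0$.

Take a smooth function $0\leq\psi(\zeta)\leq1$, supported in $|\zeta|\leq\delta_1$ and equal to $1$ for $|\zeta|\leq\delta_1/2$. Write $\beta=\beta_++\beta_1$, where
\[
\beta_+(\zeta;\xi)=\psi(\zeta)\,\beta(\zeta;\xi)+(1-\psi(\zeta))\,\frac{\beta(\zeta;\zeta)}{|\zeta|^2}\,|\xi|^2 .
\]
The form $\beta_+\in S^{-3/2}$ is nonnegative. So $\re\langle\Op(\beta_+)\eta,\eta\rangle\geq-C\eps G^2$ by (\ref{eq:garding}).

The form $\beta_1$ vanishes for $|\zeta|\leq\delta_1/2$, and $\beta_1(\zeta;\zeta)=0$. Decompose a complex covector as $\xi=\xi_\parallel+\xi_\perp$, with $\xi_\parallel$ proportional to $\zeta$ and $\xi_\perp=|\zeta|^{-2}\iota_\zeta(\zeta\wedge\xi)$. Viewing $\beta_1$ as an endomorphism, we get
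\[
\langle\beta_1\xi,\xi\rangle=\re\langle\beta_1(\xi+\xi_\parallel),\xi_\perp\rangle=\re\langle g(\zeta)\xi,\zeta\wedge\xi\rangle,
\]
where $g\in S^{-5/2}$ maps one-forms to two-forms. By (\ref{eq:comp}),
\[
\re\langle\Op(\beta_1)\eta,\eta\rangle=\re\langle\Op(g)\eta,D\wedge\eta\rangle+O(\eps)G^2 .
\]
Now $D\wedge\eta=ih^2\omega\,u\,d\alpha$ by (\ref{eq:curl}). The first term on the right is therefore bounded in absolute value by
\[
C\eps^2\nu\,G\,\|u\|_{-5/4}\leq C\eps G\cdot\eps\nu\|u\|_{-1/4}\leq C\eps G^2,
\]
where the last step is Lemma \ref{lem:weak}. This proves the required lower bound.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:region}]
Fix $\omega$ with $\Lambda:=\lambda+\nu^2>0$. Let $\cH^\infty=H^\infty(M)\cap\ker\Pi$, and let $\cH_\omega$ be its completion for the norm $\cE^{1/2}$. By (\ref{eq:diss}), (\ref{eq:D}) and (\ref{eq:N}), we have $\frac d{dt}\cE(\cL_tu)\leq2\cE(\cL_tu)$ for $u\in\cH^\infty$. So $(\cL_t)_{t\geq0}$ extends to a strongly continuous semigroup on $\cH_\omega$, of norm at most $e^t$. Let $P$ be its generator. The space $\cH^\infty$ is dense, invariant and contained in the domain of $P$, hence it is a core.

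Let $s=\sigma+i\omega$ with $-1\leq\sigma\leq2$, let $u\in\cH^\infty$, and put $f=(s-X)u$. Then $(X-i\omega)u=\sigma u-f$. Using (\ref{eq:diss}), (\ref{eq:D}) and the second inequality of (\ref{eq:N}),
\[
2\re\cE(f,u)=2\sigma\cE(u)-2\re\cE(Xu,u)\geq(2\sigma+c\eps^2\Lambda)\cE(u)-C\eps^2\big(\sigma^2\cE(u)+\cE(f)\big).
\]
We now fix $\eps$ so small that all previous statements hold and $C\eps^2\leq1$ in this inequality. This choice does not depend on $\omega$, $\lambda$ or $\Gamma$, and from now on constants may depend on it.

The quantity $2\sigma-\sigma^2$ is nonnegative on $[0,2]$ and is at least $-3|\sigma|$ on $[-1,0]$. So there is $c_2>0$ such that, for $-c_2\Lambda\leq\sigma\leq2$,
\[
c_2\Lambda\,\cE(u)\leq2\,\cE(f)^{1/2}\cE(u)^{1/2}+\cE(f).
\]
Since $\Lambda\leq2$, this gives
\begin{equation}\label{eq:apriori}
\|u\|_{\cH_\omega}\leq C\Lambda^{-1}\|(s-P)u\|_{\cH_\omega}.
\end{equation}
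The estimate extends to the domain of $P$. The point $2+i\omega$ is in the resolvent set, and the norm of a resolvent tends to infinity at the boundary of the spectrum. Hence the whole segment $[-c_2\Lambda,2]+i\omega$ is in the resolvent set, with resolvent bounded by $C\Lambda^{-1}$.

Let $u\in\cH^\infty$ and $v\in H^1(M)$. By (\ref{eq:dual}) and (\ref{eq:E}), the pairing with $v$ is a continuous functional on $\cH_\omega$, of norm at most $C\|v\|_{1/4}$. For $\re s>1$ we have $\widehat C_{u,v}(s)=\langle(s-P)^{-1}u,v\rangle$. This formula continues $\widehat C_{u,v}$ to a thin rectangle around the segment. The continuations obtained for different $\omega$ agree where they overlap, since they agree for $\re s>1$. On the segment,
\[
|\widehat C_{u,v}(s)|\leq C\Lambda^{-1}\|u\|_{1/4}\|v\|_{1/4}.
\]
By (\ref{eq:dual}), $\|u\|_{1/4}\leq C(\|u\|+\|Du\|)\leq C\jo^{1/2}\|u\|_{H^1}$, and likewise for $v$. This proves (\ref{eq:region}) for $\sigma\leq2$. For $\sigma\geq2$ it follows from unitarity. The case of general $u\in H^1(M)$ follows by density.
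\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
We may assume $\Pi u=0$. First let $u\in\cH^\infty$ and put $u_1=(3-X)^3u$. By the spectral theorem for the unitary group $\cL_t$,
\[
C_{u,v}(t)=\frac1{2\pi i}\int_{\re s=1}e^{st}(3-s)^{-3}\,\widehat C_{u_1,v}(s)\,ds\qquad(t\geq0).
\]
Theorem \ref{thm:region} allows us to move the contour to $\re s=-c_3\lambda$, for a constant $c_3>0$. Since $\int_\R\jo^{-2}(\lambda+\nu^2)^{-1}d\omega\leq C\lambda^{-1/2}$, we obtain
\begin{equation}\label{eq:H4}
|C_{u,v}(t)|\leq C\lambda^{-1/2}e^{-c_3\lambda t}\|u\|_{H^4}\|v\|_{H^1}.
\end{equation}

For $0<\delta\leq1$, let $J_\delta$ be the operator (\ref{eq:J}) with $\omega=0$ and $h=\delta$. The geodesic flow of the metric of $M$ preserves the measure $\rho(w)\,dw\,dx$ on $TM$. Hence $J_\delta$ preserves $\ker\Pi$, and $\|u-J_\delta u\|\leq C\delta\|du\|$. Schur's test gives $\|J_\delta u\|_{H^k}\leq C_k\delta^{-k}\|u\|$ for every $k$.

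For $u\in H^1(M)$ we apply (\ref{eq:H4}) to $J_\delta u$ and use unitarity for $u-J_\delta u$. This gives
\[
|C_{u,v}(t)|\leq C\big(\delta+\delta^{-4}\lambda^{-1/2}e^{-c_3\lambda t}\big)\|u\|_{H^1}\|v\|_{H^1}.
\]
The choice $\delta=e^{-c_3\lambda t/5}$ proves (\ref{eq:mixing}).

For the converse, let $\Pi u=0$, $\|u\|=1$ and $y=\|du\|$. Since $\|\cL_tu-u\|\leq ty$, the hypothesis gives $1-ty\leq\frac14(1+y^2)$. So either $y\geq1$ or $y\geq1/(2t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
We recall why $\lambda(N)>0$. By \cite{Eb}, the complement of a compact subset of $N$ is a finite union of quotients of horoballs by parabolic groups. On each of them there is a $C^2$ Busemann function $B$ with $|\nabla B|=1$ and, by Riccati comparison, $\mathrm{div}\nabla B\geq ad$. For $f$ compactly supported in such an end,
\[
ad\,\|f\|^2\leq\int|f|^2\,\mathrm{div}\nabla B\leq2\|f\|\|df\| .
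\]
By the decomposition principle \cite{DL}, the essential spectrum of the Laplacian lies in $[(ad)^2/4,\infty)$. The eigenvalue $0$ is simple, so $\lambda(N)>0$.

By Lemma \ref{lem:geod}, Theorem \ref{thm:mixing} applies. Since the volume is finite, a bounded $\beta$-H\"older function satisfies $\|u-J_\delta u\|\leq A\delta^\beta\|u\|_{C^\beta}$ and $\|J_\delta u\|_{H^1}\leq A\delta^{-1}\|u\|_{C^\beta}$, with $A$ depending on $N$. Apply (\ref{eq:mixing}) to $J_\delta u$ and $J_\delta v$, with $\delta=e^{-c\lambda t/3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:covers}]
All coverings of $N_0$ have the same curvature bounds. By Lemma \ref{lem:geod} and Theorem \ref{thm:mixing}, a uniform exponential bound is therefore equivalent to a uniform positive lower bound for $\lambda$. For finite coverings, such a lower bound is equivalent to the expander property \cite{Br2}. For an infinite normal covering, $\lambda>0$ is equivalent to non-amenability of the deck group \cite{Br1}.
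\end{proof}

\end{document}
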